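\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}
\DeclareMathOperator{\cl}{cl}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\begin{document}
\sloppy

\title[Rota's Basis Conjecture]{Rota's Basis Conjecture for all but polylogarithmically many bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any $n-O(\log^2 n)$ disjoint bases of a rank-$n$ matroid can be partitioned into $n$ independent transversals. It follows that, over a finite field, Rota's Basis Conjecture holds with high probability when $C\log^2 n$ of the bases are random and the rest are arbitrary, where $C$ is an absolute constant.
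\end{abstract}
\maketitle

\section{Introduction}

A \emph{transversal} of disjoint sets $B_1,\dots,B_k$ consists of one element from each set, and a \emph{partial transversal} is a subset of a transversal. Rota made the following conjecture in 1989; see~\cite{HR}.

\begin{conjecture}[Rota's Basis Conjecture]\label{conj}
The union of $n$ disjoint bases of a rank-$n$ matroid can be partitioned into $n$ independent transversals.
\end{conjecture}

In other words, the bases can be written as the rows of a table whose columns are independent. This is known for paving matroids~\cite{GH}, and for real vectors when $n-1$ or $n+1$ is an odd prime~\cite{Dr,Gl}. For general matroids, most work has counted the columns that can be completed. Dong and Geelen~\cite{DG} obtained $\frac{n}{7\log n}$ columns, Buci\'c, Kwan, Pokrovskiy and Sudakov~\cite{BKPS} obtained $(\frac12-o(1))n$, and Montgomery and Sauermann~\cite{MS}, building on Pokrovskiy~\cite{Po}, obtained $(1-o(1))n$.

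Those results may leave part of every basis out of the table. If we insist on placing every element, the question becomes how many bases can be accommodated. The best earlier bound that we know of is $(\frac12-o(1))n$, which comes from work on Kahn's Basis Conjecture~\cite{BKPS2}. We accommodate all but polylogarithmically many.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, if $B_1,\dots,B_k$ are disjoint bases of a rank-$n$ matroid and $k\le n-C\log^2 n$, then $B_1\cup\dots\cup B_k$ can be partitioned into $n$ independent transversals.
\end{theorem}

Sauermann~\cite{Sa} proved that Conjecture~\ref{conj} holds with high probability for $n$ random bases of $\mathbb F_q^n$, and K\"uhn~\cite{Ku} did the same for random spanning trees. Theorem~\ref{thm:main} shows that, in Sauermann's theorem, very few of the bases need to be random.

\begin{theorem}\label{thm:random}
There is a constant $C$ with the following property. Let $C\log^2n\le h\le n$, fix any $n-h$ bases of $\mathbb F_q^n$, and choose $h$ more bases independently and uniformly at random. With probability $1-O(n^{-1}\log^2n)$, the multiset union of the $n$ bases can be partitioned into $n$ independent transversals.
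\end{theorem}

We do not prove Conjecture~\ref{conj} itself. Our argument depends throughout on the room that the missing bases leave in each column.

The rest of this section sets out the argument, and the longer proofs are in Section~\ref{sec:details}. We first use topology and random choices to build a table with one empty cell in each row. We then fill these cells one at a time.

Let $\eps=10^{-3}$, let $K$ be a sufficiently large multiple of $\eps^{-3}$, and put
\begin{gather*}
\ell=\lceil\log_2n\rceil,\qquad D=10\ell^2,\qquad s=\lceil\eps^6n\rceil,\\
\kappa=K\ell,\qquad m=4\kappa^2,\qquad \lambda=\eps^3\kappa^2.
\end{gather*}
By enlarging $C$, and adding parallel copies of $B_1$, we may assume in Theorem~\ref{thm:main} that $n$ is large in terms of $K$ and that $k=n-m$. Let $M$ be the restriction of the matroid to $E=B_1\cup\dots\cup B_k$. We write $r(X/Y)$ for $r(X\cup Y)-r(Y)$, and the \emph{corank} of $X$ is $n-r(X)$. A set is \emph{$d$-colourable} if it is a union of $d$ independent sets. By Edmonds' theorem~\cite{Ed}, $X$ is $d$-colourable if and only if $|X\cap F|\le d\,r(F)$ for every flat $F$.

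An \emph{array} is a sequence $(I_1,\dots,I_n)$ of disjoint independent partial transversals, called its \emph{columns}. The elements of $B_i$ belong to \emph{row} $i$. The \emph{entry} in the \emph{cell} $(i,b)$ is the element of $B_i\cap I_b$; if there is none, the cell is a \emph{hole}. An element in no column is \emph{unused}. Our aim is an array with no holes.

An array is \emph{prepared} if $\{1,\dots,n\}$ has a partition $(\cA,\cT,\cL)$, and there are disjoint sets $\cT_j\subseteq\cT$ for $0\le j\le\log_2(\eps^5n)$, such that the following hold.
\begin{enumerate}
\item[(P1)] $|\cL|\le2\eps n$ and $|\cT|\le\eps^2n$. Each row has exactly one hole, which lies in a column of $\cL$. The set of unused elements is $\eps^{-1}$-colourable.
\item[(P2)] If $J\subseteq\cA$ and $X\subseteq B_i$ both have size $s$, then $\sum_{b\in J}r(X/I_b)>3Dn$.
\item[(P3)] If $X$ is an independent set of size $2^j$ and $G$ is a flat of rank less than $2^{j+1}$, then, for at least $2^{j+1}/\eps$ indices $b\in\cT_j$, there are $e\in X$ and $f\in I_b-G$ in a common row such that $I_b-f+e$ is independent.
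\item[(P4)] For each flat $F$ of corank $c\ge m$ there are bases $Y_1\subseteq B_1,\dots,Y_k\subseteq B_k$ of $M/F$ such that at most $5\eps cn$ elements of $Y_1\cup\dots\cup Y_k$ lie in columns of $\cT$.
\end{enumerate}

Theorem~\ref{thm:main} is immediate from the next two results.

\begin{theorem}\label{thm:prepare}
There is a prepared array.
\end{theorem}

\begin{theorem}\label{thm:complete}
If there is a prepared array, then there is an array with no holes.
\end{theorem}

Topological methods were brought to the conjecture by Aharoni and Berger~\cite{AB}. For Theorem~\ref{thm:prepare} we use a different one, the result behind the optimal coloured Tverberg theorem of Blagojevi\'c, Matschke and Ziegler~\cite{BMZ}. We state it in the form proved by Vre\'cica and \v Zivaljevi\'c~\cite{VZ}. The \emph{chessboard complex} $\Delta_{p,a}$ has as its faces the $p$-tuples of disjoint subsets of an $a$-element set, each of size at most one. The group $\mathbb Z_p$ acts on it by cyclic shifts, as it does on $\mathbb W_p=\{x\in\mathbb R^p:\sum x_i=0\}$. We write $*$ for the join.

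\begin{theorem}[\cite{BMZ,VZ}]\label{thm:BMZ}
If $p$ is prime and $d\ge1$, then there is no $\mathbb Z_p$-equivariant continuous map from $(\Delta_{p,p-1})^{*d}*\Delta_{p,1}$ to the unit sphere of $\mathbb W_p^{\oplus d}$.
\end{theorem}

\begin{lemma}\label{lem:colour}
Let $p$ be prime. If the ground set of a matroid is $(p-1)$-colourable, and is partitioned into classes of size at most $p-1$, then it can be partitioned into $p$ independent partial transversals of these classes.
\end{lemma}

\begin{proof}
After adding coloops, we may assume that there are $d$ classes of size $p-1$ and one more class of size $1$. Let $N=d(p-1)$. The $p$-tuples $(X_1,\dots,X_p)$ of disjoint partial transversals are the faces of the complex $\Sigma$ in Theorem~\ref{thm:BMZ}. Send each nonempty face to $(\cl(X_1),\dots,\cl(X_p))$, and let $Q$ be the image, ordered by inclusion in each coordinate. This gives an equivariant map from $\Sigma$ to the order complex of $Q$.

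If $X_1,\dots,X_p$ had a common nonempty closure $F$, then $|F|\ge p\,r(F)$, contrary to $(p-1)$-colourability. So $\mathbb Z_p$ acts freely on $Q$, and hence on its order complex. If the lemma fails, then $1\le\sum r(X_i)\le N$ for every nonempty face, so the order complex has dimension at most $N-1$. The sphere in Theorem~\ref{thm:BMZ} is $(N-2)$-connected, so any free $\mathbb Z_p$-complex of such a dimension maps to it equivariantly~\cite[Lemma 6.2.2]{Ma}. This contradicts Theorem~\ref{thm:BMZ}.
\end{proof}

We turn to Theorem~\ref{thm:complete}. An \emph{insertion} is the placing of one element in one column. Given an array whose set of unused elements is $U$, an \emph{augmentation} is a change to another array that
\begin{itemize}
\item fills one hole and uses one element of $U$, leaving no new holes and no new unused elements;
\item makes at most $D$ insertions in columns of $\cA$;
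\item adds at most one element to the union of the columns of $\cT$; and
\item changes at most one column of each $\cT_j$, and none unless $r(U)<2^{j+1}$.
\end{itemize}

In the next three lemmas, $(I_1,\dots,I_n)$ is an array that is obtained from a prepared array by augmentations and still has a hole. The first lemma says that the columns of $\cA$ can fill most holes using most elements.

\begin{lemma}\label{lem:absorb}
There is a flat $W$ with $r(W)<\eps^5n$, and there is a set of \emph{flexible} cells in the columns of $\cA$, omitting fewer than $s$ of these columns in each row, with the following property.

Consider a second array in which at most $2\ell$ columns of $\cA$ have been changed, by deletions and at most $2\ell$ insertions. Take at most $2\ell$ of its holes, all at flexible cells, and suppose that they are paired with distinct unused elements outside $W$, each in the row of its hole. Then we can fill these holes and use these elements, leaving no new holes or unused elements, by changing only columns of $\cA$ and making at most $D-2\ell$ further insertions.
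\end{lemma}

The other two lemmas bring an unused element and a hole into the positions that Lemma~\ref{lem:absorb} requires.

\begin{lemma}\label{lem:element}
By changing only columns of $\cT$, in the way permitted in an augmentation and without altering the set of holes, we can ensure that some unused element lies outside $W$.
\end{lemma}

\begin{proof}
The set $U$ of unused elements is always $\eps^{-1}$-colourable. So earlier augmentations changed $\cT_j$ only when $|U|<2^{j+1}/\eps$, and they have changed fewer than $2^{j+1}/\eps$ of its columns. Thus, for any $X$ and $G$ as in (P3), at least one column of $\cT_j$ still has the property stated there.

Let $j_0=\lfloor\log_2r(U)\rfloor$ and $L_{j_0}=U$. Suppose that $L_j\subseteq W$ and $r(L_j)\ge2^j$. Then $2^j<\eps^5n$, so $\cT_j$ is defined. Form $L_{j+1}$ by adding to $L_j$ each entry $f$ of a column $b\in\cT_j$ for which $I_b-f+e$ is independent for some $e\in L_j$ in the row of $f$. We have $r(L_{j+1})\ge2^{j+1}$, since otherwise we could take $X\subseteq L_j$ and $G=\cl(L_{j+1})$ above. Hence some $L_j$ has an element outside $W$. This element is released by a chain of swaps within one row, which starts from an element of $U$ and uses at most one column from each of $\cT_{j_0},\dots,\cT_{j-1}$.
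\end{proof}

\begin{lemma}\label{lem:hole}
After the change in Lemma~\ref{lem:element}, let $e$ be an unused element outside $W$. Without changing the columns of $\cT$, we can fill the hole in the row of $e$ and obtain a second array as in Lemma~\ref{lem:absorb}, in which the paired holes are exactly the new holes, and the paired elements are exactly $e$ and the newly unused elements.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
While there is a hole, apply Lemma~\ref{lem:element}, then Lemma~\ref{lem:hole} to the element that it supplies, and then Lemma~\ref{lem:absorb}. The combined change is an augmentation. After $k$ augmentations there are no holes.
\end{proof}

\section{Technical details}\label{sec:details}

We first prove the two outstanding lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
The columns of $\cA$ have no holes. An insertion lowers $r(X/I_b)$ by at most one and a deletion does not lower it. There have been at most $Dn$ insertions in these columns, so (P2) gives
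\begin{equation}\label{eq:mix}
\sum_{b\in J}r(X/I_b)>2Ds\qquad\text{whenever }J\subseteq\cA,\ X\subseteq B_i,\ |J|=|X|=s.
\end{equation}
Say that $b$ \emph{accepts} $e$ if $e\notin\cl(I_b)$. For each row $i$, define a digraph $G_i$ on $\cA$ with an arc from $b$ to $b'$ when $b$ accepts the entry in $(i,b')$. By~\eqref{eq:mix}, there are more than $2Ds$ arcs from any $s$ vertices to any $s$ vertices.

\begin{claim}
There are sets $O_i,O_i'\subseteq\cA$, each omitting fewer than $s$ vertices, such that, for each set $Z$ of at most $D$ vertices, each $u\in O_i-Z$ and each $v\in O_i'-Z$, there is a directed path from $u$ to $v$ in $G_i-Z$ with at most $2\ell+2$ vertices.
\end{claim}

\begin{proof}[Proof of claim]
We use the usual method of passing to an expander. Starting from $G_i$, repeatedly delete a nonempty set $S$ of at most $s$ vertices that has fewer than $|S|+D$ out-neighbours outside $S$ in what remains. Suppose that the set $Q$ of deleted vertices reaches size at least $s$, and stop at the first such time, so that $|Q|<2s$. Let $Q'$ consist of the out-neighbours, at the time of deletion, of the deleted sets of size at least $D$. Then $|Q'|<4s$, and every vertex of $Q$ has fewer than $2D$ arcs to $\cA-Q-Q'$. This contradicts~\eqref{eq:mix}. So fewer than $s$ vertices are deleted, and we let $O_i$ be the set that remains. Define $O_i'$ in the same way with the arcs reversed.

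The set of vertices reached from $u$ within $O_i-Z$ at least doubles at each step until its size exceeds $s$, which takes at most $\ell$ steps. The same holds backwards from $v$ within $O_i'-Z$. By~\eqref{eq:mix}, there is an arc from the first set to the second.
\end{proof}

Let $\Phi_i$ be the set of entries in row $i$ of the columns in $O_i$. For $b\in\cA$, declare $(i,b)$ to be \emph{flexible} if $r(\Phi_i/I_b)>2D$. Call $e\in B_i$ \emph{absorbable} if more than $D$ columns in $O_i'$ accept it. By~\eqref{eq:mix}, each row has fewer than $s$ inflexible cells in $\cA$ and fewer than $s$ elements that are not absorbable.

Call an entry of a column in $\cA$ \emph{bad} if it is not absorbable or its cell is not flexible. Say that $v\in\cA$ \emph{suits} $e\in B_i$ if the entry in $(i,v)$ is absorbable and the bad entries of $I_v$ do not span $e$. Let $W$ be the closure of the set of elements that at most $D$ columns suit. If $X$ is independent and $|X|\ge\eps^5n$, then the number of pairs $(e,v)\in X\times\cA$ for which $v$ does not suit $e$ is at most
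\[ s|X|+2sn\le3\eps n|X|. \]
So more than $D$ columns suit some element of $X$. It follows that $r(W)<\eps^5n$.

These definitions refer to $(I_1,\dots,I_n)$ and stay fixed. Starting from the second array, we treat the pairs in turn. Call a column of $\cA$ \emph{fresh} if it has not been changed so far. Each pair will take at most $4\ell+7$ insertions, and $2\ell+2\ell(4\ell+7)\le D$. Every column that we change receives an insertion, so at all times at most $D$ columns of $\cA$ are not fresh. Let the hole $(i,b)$ be paired with $e$.

Suppose first that $e$ is absorbable. As $(i,b)$ is flexible, more than $D$ elements of $\Phi_i$ lie outside the present span of column $b$. One of them is in a fresh column $u\in O_i$, and some fresh $v\in O_i'$ accepts $e$. The claim gives a path from $u$ to $v$ through fresh columns. In row $i$, move the entry of $u$ to column $b$, move the entry of each later column on the path to its predecessor, and put $e$ in column $v$. Each of these columns receives an element outside its span, so it stays independent. This takes at most $2\ell+3$ insertions, and it does not require that $e\notin W$.

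In general, since $e\notin W$, some fresh column $v$ suits $e$. Let $f$ be its entry in row $i$. If $I_v-f+e$ is independent, replace $I_v$ with it. Otherwise its unique circuit contains an element $z\in I_v-f$ that is not bad. In that case replace $I_v$ with $I_v-f-z+e$, and pair $z$ with the flexible cell that it leaves. In both cases pair $f$ with $(i,b)$. As $f$ and $z$ are absorbable, we finish by applying the previous paragraph once or twice.
\end{proof}

The doubling argument in the next proof is adapted from the cascades of~\cite{BKPS}.

\begin{proof}[Proof of Lemma~\ref{lem:hole}]
Write $(I_1,\dots,I_n)$ for the array after the change in Lemma~\ref{lem:element}. At most $n$ elements have entered the union of the columns of $\cT$, so (P4) holds with $6\eps cn$ in place of $5\eps cn$. Call a column of $\cA$ \emph{rich} if fewer than $n/2$ of its cells are inflexible. Call the other columns of $\cA$, and all those of $\cL$, \emph{poor}. At most $2s$ columns of $\cA$ are poor, so there are at most $3\eps n$ poor columns.

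We move an \emph{active} hole through the array, never returning to a row that it has left. It is always paired with an unused element outside $W$ from its row. Initially it is the hole $(i_0,b_0)$ in the row of $e$, and it is paired with $e$. There are two kinds of move.

\emph{Sliding.} Let the active hole be $(i,b)$ and let $I$ be the present content of column $b$. Let $\Psi$ be the set of entries in row $i$ at flexible cells of rich columns, so that $|\Psi|\ge|\cA|-3s-1\ge(1-3\eps)n$. If some $f\in\Psi$ is outside $\cl(I)$, we move $f$ to $(i,b)$. The active hole is then at a flexible cell, and we have finished.

Otherwise, since $\Psi$ is independent, its fundamental circuits with respect to $I$ cover at least $|\Psi|$ elements of $I$. Call a row $a$ \emph{usable} if it has not been visited, and $I$ has an entry $z\notin W$ in row $a$ that lies in the fundamental circuit of some $f\in\Psi$. We shall make at most $\ell$ slides, so at least $(1-4\eps)n$ rows are usable. To slide to row $a$, move $f$ to $(i,b)$ and remove $z$. The flexible cell left by $f$ inherits the element that was paired with $(i,b)$. The active hole becomes $(a,b)$, paired with $z$, and the column still spans $\cl(I)$. If $b$ is rich, then we can choose $a$ so that $(a,b)$ is flexible, and again we have finished.

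\emph{Stealing.} After this slide, any $y\in B_a-\cl(I)$ that lies in another column $b'$ may be moved to $(a,b)$. The active hole becomes $(a,b')$, still paired with $z$.

We alternate the two moves. It suffices to finish within $\ell$ slides, for then we have changed at most $2\ell$ columns, made at most $2\ell$ insertions and created at most $\ell+1$ holes. Suppose that this is impossible. For $0\le t\le\ell-1$ we construct distinct poor columns $b_t$ and nonempty sets $A_t$ of rows such that, for each $i\in A_t$, some sequence of $t$ slides and $t$ steals takes the active hole through $b_0,\dots,b_t$ to $(i,b_t)$. Start with $A_0=\{i_0\}$.

Given $A=A_t$, where $t\le\ell-2$, fix such a sequence for each $i\in A$. For a set $A'$ of rows, let $F(A')$ be the closure of the entries of $I_{b_t}$ outside those rows. Slides take $f$ only from rich columns, so after the sequence for $i$ the span of column $b_t$ is $F(\{i\})$. The flat $F(A)$ has corank $c\ge m+|A|$; let $Y_1,\dots,Y_k$ be as in (P4) for this flat.

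For each row $a$, let $A^a$ be the set of $i\in A$ for which $a$ is usable after the sequence for $i$. Suppose that $A^a\ne\emptyset$. Since $I_{b_t}$ is independent, $F(A^a)=\bigcap_{i\in A^a}F(\{i\})$. This flat contains at most $|A-A^a|$ elements of $Y_a$. So at least
\[ c-|A-A^a|\ge c\,|A^a|/|A| \]
elements of $Y_a$ lie outside $F(\{i\})$ for some $i\in A^a$. Summing over $a$, we obtain at least $(1-4\eps)cn$ elements. At most $6\eps cn$ of them lie in columns of $\cT$, and at most $\ell n$ are unused or lie in the columns $b_0,\dots,b_t$. This leaves at least $cn/2$ elements, each of which can be stolen at the next step.

None of them is in a rich column, or we could finish. So some poor column $b_{t+1}$ contains at least $c/(6\eps)\ge2c$ of them, and we let $A_{t+1}$ be the set of their rows. Thus $|A_{t+1}|\ge2(m+|A_t|)$, which gives the contradiction $|A_{\ell-1}|\ge2^{\ell-1}m>n$.
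\end{proof}

Theorem~\ref{thm:prepare} needs two more lemmas. The first uses Greene's exchange theorem~\cite{Gr}: if $B$ and $B'$ are bases and $X\subseteq B$, then there is $X'\subseteq B'$ such that $(B-X)\cup X'$ and $(B'-X')\cup X$ are both bases.

\begin{lemma}\label{lem:split}
For each integer $p$ with $1\le p\le\eps^2n$ there is a $p$-colourable set $P$, with exactly $p$ elements in each row, such that $E-P$ is $(k-\lfloor pk/n\rfloor)$-colourable and the following holds. For each flat $F$ of corank $c\ge m$ there are bases $Y_i\subseteq B_i$ of $M/F$ with $\sum_i|Y_i\cap P|\le4\eps cn$.
\end{lemma}

\begin{proof}
We build $P$ row by row, maintaining a partition of $E$ into $k$ bases that includes all the unprocessed rows. One basis $B$ is \emph{current}, and each of the others is contained in $P$ or disjoint from it. For $i=1$ take $B=X_1=B_1$. For $i\ge2$ use Greene's theorem to exchange $B-P$ with a set $X_i\subseteq B_i$. If $|X_i|>p$, add a uniformly random $p$-element subset of $X_i$ to $P$. Otherwise add all of $X_i$, so that $B\subseteq P$. In that case the other basis of the exchange becomes current, and we also add any $p-|X_i|$ elements of $B_i-X_i$ to $P$. At the end $\lfloor pk/n\rfloor<p$ of the bases lie inside $P$, which gives both statements about colourability.

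The number $n-|X_i|$ is the remainder of $p(i-1)$ on division by $n$. So at most $p(\eps n/p+1)\le2\eps n$ rows have $|X_i|<\eps n$. Choose the sets $Y_i$ for each $F$ in advance. These rows contribute at most $2\eps cn$ to the sum. For each other row, conditional on the earlier choices, $|Y_i\cap P|$ is hypergeometric with mean at most $\eps c$, so its moment generating function is at most that of a binomial variable with the same mean~\cite{Ho}. By the Chernoff bound, the other rows contribute more than $2\eps cn$ with probability at most $e^{-\eps mn/3}$. There are at most $n^{2n}$ flats, so the union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $\mu\in\{\kappa,\lambda\}$, and let $V$ contain each element of $E$ independently with probability $\mu/n$. With high probability,
\[ \bigl|\,|V\cap F|-\mu|F|/n\,\bigr|\le\eps\mu\,r(F)/4\quad\text{for every flat }F, \]
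and hence $V$ is $2\mu$-colourable.
\end{lemma}

\begin{proof}
A flat of rank $a\ge1$ has at most $an$ elements, so it fails with probability at most $2e^{-\eps^2\mu a/48}\le2n^{-3a}$. There are at most $n^{2a}$ such flats.
\end{proof}

We shall also use the fact that a set with at least $d$ elements in each row contains a $\lceil n/d\rceil$-colourable transversal. Indeed, an independent transversal of any $d$ rows can be chosen greedily.

\begin{proof}[Proof of Theorem~\ref{thm:prepare}]
The primes below exist by the Prime Number Theorem.

\emph{Step 1: an array with at most two holes in each row.} Choose a prime $p_1$ between $\eps^2n/2$ and $\eps^2n$, and let $P$ be given by Lemma~\ref{lem:split} with $p=p_1-1$. Lemma~\ref{lem:colour} partitions $P$ into $p_1$ columns. Keep a set $\cC$ of $t\ge p_1/2$ of them, where $p_2=n-t$ is prime. Let $E'$ be the set of elements outside these $t$ columns. Its rows have size $p_2$ or $p_2+1$, and the number of independent sets needed to cover it is at most
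\[ p_1-t+(n-p_1+1)(1-m/n)+1\le p_2-m/2-1. \]
Remove a $4$-colourable set $Z$ from $E'$ so that $p_2-1$ elements remain in each row.

Take a set $V$ satisfying Lemma~\ref{lem:sample} with $\mu=\kappa$. For each element of $V$, introduce a new class of $\kappa$ \emph{dummy} elements parallel to it. The dummy elements form an $(m/2)$-colourable set. So Lemma~\ref{lem:colour} partitions them, together with $E'-Z$, into $p_2$ independent partial transversals. Ignoring the dummy elements, and including the columns of $\cC$, we obtain an array $(T_1^0,\dots,T_n^0)$ with at most two holes in each row. Its set of unused elements is $Z$.

\emph{Step 2: the partition of the columns.} For each cell $(i,b)$ fix an $m$-element set $Y_{i,b}\subseteq B_i$ with $r(Y_{i,b}/T_b^0)=m$. Put each column in $\cL$ independently with probability $\eps$. No column contains two elements of $Y_{i,b}$ or two dummy elements of one class. So, by the Chernoff bound, we can fix an outcome in which
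\begin{itemize}
\item $|\cL|\le1.1\eps n$ and $|\cL\cap\cC|\le t/2$;
\item each element of $V$ has at least $\eps\kappa/2$ of its dummy copies in columns of $\cL$; and
\item each $Y_{i,b}$ has at least $\eps m/2$ elements in $Z$ or in columns of $\cL$.
\end{itemize}
Add to $\cL$ the columns with more than $\lambda$ holes, of which there are at most $2n/\lambda$. Then add columns outside $\cC$ until $|\cL|$ is a prime $p_3$ between $1.5\eps n$ and $2\eps n$. Let $\cT=\cC-\cL$, and let $\cA$ consist of the remaining columns. Since $|\cT|\ge\eps^2n/10$, we can choose the disjoint sets $\cT_j\subseteq\cT$ with
\[ |\cT_j|=\lceil\eps^{-2}2^j+\eps^3n/\ell\rceil. \]

\emph{Step 3: the columns of $\cA\cup\cT$.} These columns will receive new elements from $Z$ and from the columns of $\cL$. Suppose that column $b$ has received at most $3\lambda$ elements, and that at most $3\lambda$ have been taken from row $i$. As $\eps m/2>6\lambda$, some element of $Y_{i,b}$ is still available and is not spanned by $T_b^0$ and the elements already received. Using this greedily, fill all the holes in the columns $b\in\cA\cup\cT$, and call the resulting transversals $T_b$.

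Now make each column of $\cT$ \emph{idle} independently with probability $1/2$. Independently, let $R$ contain each element of $E$ with probability $\lambda/n$. With high probability $R$ is $2\lambda$-colourable, and has at most $2\lambda$ elements in each row and in each $T_b$. Let $R_b=\emptyset$ if $b$ is idle, and let $R_b=R\cap T_b$ otherwise. Continuing greedily, choose disjoint sets $N_b$ of new elements, one in the row of each element of $R_b$, such that $T_b\cup N_b$ is independent. Put
\[ I_b=(T_b-R_b)\cup N_b\qquad(b\in\cA\cup\cT). \]

\emph{Step 4: the columns of $\cL$.} Let $S$ be the set of elements outside the columns just defined. It has $p_3$ elements in each row, and $S\subseteq Z\cup R\cup\bigcup_{b\in\cL}T_b^0$. We show that $|S\cap F|\le(p_3-1)r(F)$ for every flat $F$. This is clear if $|F|\le\eps n\,r(F)/2$. Otherwise $|V\cap F|\ge\eps\kappa\,r(F)/4$, so in Step 1 the columns of $\cL$ held at least $\eps^2\kappa^2r(F)/8$ dummy elements spanned by $F$. Those columns were independent, so
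\[ |S\cap F|\le(p_3-\eps^2\kappa^2/8+4+2\lambda)\,r(F)\le(p_3-1)\,r(F). \]
Thus $S$ is $(p_3-1)$-colourable. Leave an $\eps^{-1}$-colourable transversal in $S$ unused, and use Lemma~\ref{lem:colour} to partition the rest of $S$ into columns $I_b$ for $b\in\cL$.

The resulting array satisfies (P1). It also satisfies (P4), by Lemma~\ref{lem:split}, since each column of $\cT$ has at most $3\lambda\le\eps m$ elements outside $P$. We finish by showing that (P2) and (P3) hold with high probability over the random choices in Step 3, however the sets $N_b$ are chosen.

\begin{claim}
With high probability \textup{(P2)} holds.
\end{claim}

\begin{proof}[Proof of claim]
Fix $J$ and $X$. For $b\in J$ choose $Q_b\subseteq T_b$ such that $T_b-Q_b$ is a maximal subset of $T_b$ that is independent in $M/X$. Then $|Q_b|\ge k-(n-s)=s-m$. The independent set $I_b\cup R_b$ is spanned by $X\cup I_b\cup(R_b-Q_b)$, so
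\[ r(X/I_b)\ge|R\cap Q_b|. \]
The sum of the right-hand sides over $b\in J$ is binomial, with mean at least $s(s-m)\lambda/n\ge8Dn$ because $K$ is large. So it is at most $3Dn$ with probability at most $e^{-Dn}$. There are at most $n4^n$ choices for $J$ and $X$.
\end{proof}

\begin{claim}
With high probability \textup{(P3)} holds.
\end{claim}

\begin{proof}[Proof of claim]
Write $x=2^j$ and $\tau=|\cT_j|$. Let $f(e,b)$ be the element of $T_b$ in the row of $e$, and say that $e$ \emph{fits} $b$ if $e\notin\cl(T_b-f(e,b))$. With high probability the following holds for every $j$: at least $\tau/3$ columns of $\cT_j$ are not idle, and each element that fits at least $\tau/10$ columns of $\cT_j$ fits at least $\tau/30$ idle ones. Fix such a choice of idle columns, and fix $X$ and $G$.

Each row has fewer than $2x$ elements in $G$. So, if some $e\in X$ fits at least $\tau/10$ columns of $\cT_j$, then at least $\tau/30-2x\ge2x/\eps$ idle columns are as required. Assume that there is no such $e$. Consider the pairs $(e,b)\in X\times\cT_j$ such that $b$ is not idle, $e$ does not fit $b$, and $f(e,b)\notin G$. There are at least $x(\tau/3-\tau/10-2x)\ge x\tau/5$ of them.

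For fixed $b$, the elements $e$ in these pairs form an independent subset of $\cl(T_b)$. By Hall's theorem we can choose distinct elements $d(e,b)\in T_b$ from their fundamental circuits. As $e$ does not fit $b$, the element $d(e,b)$ is not in the row of $e$. If $d(e,b)\in R$ and $f(e,b)\notin R$, then $b$ is as required. Indeed, $f(e,b)\in I_b-G$, and $e\notin\cl(I_b)$ because $T_b\cup N_b$ is independent.

By averaging, there is for each $b$ a set $Z_b$ of rows such that, in at least a quarter of the pairs $(e,b)$, the row of $e$ is in $Z_b$ and that of $d(e,b)$ is not. Keep only these pairs. For each $b$ expose $R\cap T_b$ in the rows of $Z_b$, and discard the pairs with $f(e,b)\in R$. We may ignore outcomes in which some row has more than $2\lambda$ elements of $R$, so at least $x\tau/20-2\lambda x\ge x\tau/25$ pairs remain. Hence at least $\tau/50$ columns each lie in at least $x/50$ remaining pairs.

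The elements $d(e,b)$ in these pairs are still unexposed. Independently for each of these columns, the probability that none of them is in $R$ is at most $e^{-\lambda x/(50n)}$. As $2x/\eps\le\tau/100$, the probability that fewer than $2x/\eps$ columns are as required is at most
\[ n^{2x/\eps}\exp\left(-\frac{\lambda x\tau}{5000n}\right)\le n^{-8x}, \]
where we use $\lambda\tau/n\ge\eps^6K^2\ell$. For each $j$ there are at most $n^{6x}$ choices for $X$ and $G$.
\end{proof}

So some outcome of Step 3 gives a prepared array.
\end{proof}

Finally we deduce Theorem~\ref{thm:random}.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Theorem~\ref{thm:main}, the fixed bases can be arranged in $n$ independent columns. Let $A_b$ be the $h$-dimensional space of linear functionals that vanish on column $b$. Let $g=2\ell$, and divide $\{1,\dots,n\}$ into groups whose sizes lie between $g$ and $2g$. Order each random basis at random. We complete the columns of a group $\Gamma$ using only the vectors whose positions lie in $\Gamma$, and it suffices to show that this fails with probability $O(\ell^2/n^2)$. At a cost of at most $hq^{2g-n}$ in probability, we may treat these vectors as independent uniform elements of $\mathbb F_q^n$.

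For each of the first $h-g$ random bases, put the vector in position $b$ in column $b$. With probability at least $1-q^{-g}$ this column stays independent. Given that it does, its annihilator $A_b'$ is a uniformly random $g$-dimensional subspace of $A_b$, and these subspaces are chosen independently for different $b$. The probability that $A_b'$ meets the sum of the other $A'_{b'}$, for $b'\in\Gamma$, in a nonzero vector is at most $q^{2g^2+g-h}$. This is at most $n^{-2}$ if $C$ is large. So, with probability $1-O(\ell/n^2)$, the columns of $\Gamma$ are independent and the sum of their annihilators is direct.

Now take the remaining $g$ bases in turn. For each $b\in\Gamma$ choose a nonzero functional $\phi_b\in A_b'$ that vanishes on the present column. These functionals are linearly independent. So their values on the $\gamma=|\Gamma|$ vectors from the next basis form a uniformly random $\gamma\times\gamma$ matrix. By Hall's theorem, its nonzero entries fail to contain a perfect matching with probability at most
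\[ \sum_{a=1}^{\gamma}\binom{\gamma}{a}\binom{\gamma}{a-1}2^{-a(\gamma-a+1)}=O(\gamma2^{-\gamma})=O(\ell/n^2). \]
A perfect matching gives each column a vector outside its span. Summing over the $g$ bases gives the required bound.
\end{proof}

\end{document}
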